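\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
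\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trs}{Tr_s}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title{The Fried conjecture on locally symmetric orbifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a noncompact arithmetic locally symmetric orbifold of odd dimension and arbitrary rank. We consider the flat vector bundles on $Z$ obtained by twisting a self-dual representation of the ambient Lie group with a cuspidal unitary congruence representation of the lattice. We prove that the Ruelle zeta function of such a bundle is meromorphic on $\bC$. If the bundle is acyclic, its value at zero is the square of the analytic torsion. For neat lattices we also prove the Cheeger-M\"uller theorem for these bundles. For a neat subgroup of finite index in $\SL_3(\bZ)$, every acyclic unitary flat bundle is of this kind, so the Fried conjecture holds there with no further assumption.
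\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Ruelle zeta function of a Riemannian manifold is built from its closed geodesics, and the analytic torsion of Ray and Singer \cite{RS} from the spectrum of its Hodge Laplacian. For an acyclic flat vector bundle, the Fried conjecture \cite{F86,F87} predicts that the zeta function has a meromorphic continuation whose value at zero is the square of the torsion. In this article we prove such an identity on noncompact arithmetic locally symmetric spaces of arbitrary rank.

The compact case is well understood. Fried \cite{F86} treated hyperbolic manifolds. After the work of Moscovici and Stanton \cite{MS}, Shen \cite{Sh18} proved the conjecture for unitary flat bundles on closed locally symmetric manifolds, by means of Bismut's formula for orbital integrals \cite{B11}. In \cite{Sh21} he allowed twists by representations of the ambient group. Shen and Yu \cite{SY} extended the unitary case to compact orbifolds. On a closed manifold, the theorem of Cheeger and M\"uller \cite{Ch,Mu78,Mu93,BZ} then identifies the value at zero with a topological invariant, the Reidemeister torsion.

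The locally symmetric orbifolds of greatest arithmetic interest, such as those attached to $\SL_n(\bZ)$, are not compact. For hyperbolic manifolds with cusps, a formula of Fried type is due to Park \cite{Pa}. Analytic and Reidemeister torsions have been compared on several classes of spaces of $\bQ$-rank one, by Pfaff \cite{Pf}, Albin, Rochon and Sher \cite{ARS}, and M\"uller and Rochon \cite{MR20,MR24}. In higher rank, Matz and M\"uller \cite{MM} defined a regularized analytic torsion, and Deitmar and Hoffmann \cite{DH} proved a prime geodesic theorem for $\SL_3(\bZ)$. The lack of a general Cheeger-M\"uller theorem in this setting is pointed out in \cite{Be}. We know of no earlier proof of Fried's identity for a nonuniform lattice of real rank at least two.

Our main result is Theorem \ref{thm:B}. We first describe the bundles to which it applies.

\subsection{Flat vector bundles of cuspidal type}
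Let $\bG$ be a simply connected, almost $\bQ$-simple and $\bQ$-isotropic algebraic group over $\bQ$. Let $K$ be a maximal compact subgroup of the connected Lie group $G=\bG(\bR)$, and put $X=G/K$. We assume throughout that $m=\dim X$ is odd. Let $K_f\subset\bG(\bA_f)$ be a compact open subgroup, and set
\begin{equation}
\Gamma=\bG(\bQ)\cap K_f,\qquad Z=\Gamma\backslash X.
\end{equation}
Then $Z$ is a noncompact orbifold of finite volume. Let $\rho:\Gamma\to\mathrm{U}(r)$ be a representation that is trivial on a congruence subgroup.

\begin{defin}
We call $\rho$ \emph{cuspidal} if, for the unipotent radical $\bU$ of every proper parabolic $\bQ$-subgroup of $\bG$, no nonzero vector of $\rho$ is fixed by $\Gamma\cap\bU(\bQ)$.
\end{defin}

Every $\Gamma$ has cuspidal representations (Remark \ref{re:exist}). Let $V$ be a finite dimensional real representation of $G$ that is isomorphic to its dual. The trivial representation is an example, and so is $V_0\oplus V_0^*$ for any real $V_0$. Let $F$ be the flat orbifold vector bundle on $Z$ with holonomy $V\otimes\rho$, equipped with its canonical metric. When $\rho$ is cuspidal, we say that $F$ is \emph{of cuspidal type}. In that case the Hodge Laplacian has discrete spectrum, and we will see that the usual definitions of the analytic torsion $T(F)$ and of the Ray-Singer metric make sense.

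\subsection{The Ray-Singer metric in finite volume}
If $\Gamma$ is neat, $Z$ is diffeomorphic to the interior of a compact manifold with boundary. The determinant line of $H^\cdot(Z,F)$ then carries a Reidemeister metric. In Section \ref{Sec:RS}, we prove the following Cheeger-M\"uller theorem.

\begin{thm}\label{thm:A}
If $\Gamma$ is neat and $F$ is of cuspidal type, the Ray-Singer and Reidemeister metrics on $\det H^\cdot(Z,F)$ coincide. In particular, if $H^\cdot(Z,F)=0$, then $T(F)$ is equal to the Reidemeister torsion $\tau(F)$.
\end{thm}

As in \cite{Has,ARS}, we approximate two copies of $Z$ by closed manifolds. In higher rank the cusps collapse at several different rates, and we do not construct a model for the heat kernel there. Instead, we use Getzler's filtration, as adapted to the de Rham complex in \cite{BZ}, to show that each short loop contributes $\cO(t^{-1/2})$ to the relevant supertrace. Reduction theory shows that loops of length at most $\sqrt t$ are rare enough to absorb this singularity.

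\subsection{The Fried conjecture in finite volume}
Let $[\Gamma_+]$ be the set of conjugacy classes of semisimple elements of infinite order in $\Gamma$. A class $[\gamma]\in[\Gamma_+]$ determines a family $B_{[\gamma]}$ of closed geodesics of length $l_\gamma$. As in \cite{SY}, we weight it by
\[
\chi_{[\gamma]}=\frac{\chi_{\rm orb}(\mathbb S^1\backslash B_{[\gamma]})}{m_{[\gamma]}},
\]
where $\chi_{\rm orb}$ is the integral of the Euler form and $m_{[\gamma]}$ is the multiplicity. The family may now be noncompact, but the integral still converges (subsection \ref{sec:geod}). Set
\begin{equation}\label{eq:R}
R_F(\sigma)=\exp\Big(\sum_{[\gamma]\in[\Gamma_+]}\Tr^V[\gamma]\Tr[\rho(\gamma)]\,\chi_{[\gamma]}\,e^{-\sigma l_\gamma}\Big).
\end{equation}

\begin{thm}\label{thm:B}
Let $F$ be of cuspidal type. The series in \eqref{eq:R} converges absolutely for $\Re\sigma\gg1$, and $R_F$ extends meromorphically to $\bC$. There are $C_F\in\bR\setminus\{0\}$ and $r_F\in\bZ$, given by \eqref{eq:Cr}, such that
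\begin{equation}\label{eq:lead}
R_F(\sigma)=C_F\,T(F)^2\sigma^{r_F}+\cO(\sigma^{r_F+1})\qquad(\sigma\to0).
\end{equation}
If $H^\cdot(Z,F)=0$, then $C_F=1$ and $r_F=0$, so that
\begin{equation}
R_F(0)=T(F)^2.
\end{equation}
\end{thm}

Here $\Gamma$ may have torsion. The passage from $R_F$ to Selberg zeta functions follows \cite{MS,Sh18,Sh21}. What has to be supplied is a trace formula. Cuspidality is a condition at the finite places only, so the simple trace formula (see \cite{A05}) does not apply. Unipotent and weighted terms do occur, and an infinite number of conjugacy classes carry such terms. We show, without evaluating them, that they vanish for every class of positive length. The remaining ones only change the Selberg zeta functions by exponentials of odd polynomials, which cancel in $R_F(0)$.

\subsection{Arithmetic consequences}
Together, the two theorems give a topological formula for $R_F(0)$.

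\begin{cor}\label{cor:C}
Assume that $\Gamma$ is neat and that $F$ is acyclic and of cuspidal type. Then $R_F(0)=\tau(F)^2$. If moreover $V\otimes\rho=L\otimes_\bZ\bC$ for a $\Gamma$-stable lattice $L$, then
\begin{equation}
R_F(0)=\prod_i|H^i(\Gamma,L)|^{2(-1)^i}.
\end{equation}
\end{cor}

Such lattices $L$ exist for every $\Gamma$ when $G$ has fundamental rank one, which is the only case where $R_F$ is not identically $1$. For $\SL_3(\bZ)$, the hypothesis of cuspidality can be removed.

\begin{cor}\label{cor:D}
Let $\Gamma$ be a neat subgroup of finite index in $\SL_3(\bZ)$. Let $\rho$ be any finite dimensional unitary representation of $\Gamma$ with $H^\cdot(\Gamma,\rho)=0$, and let $F$ be the associated flat bundle. Then
\begin{equation}\label{eq:euler}
R_F(\sigma)=\prod_{[\gamma]}\det\big(1-\rho(\gamma)e^{-\sigma l_\gamma}\big)^{-1},
\end{equation}
where $[\gamma]$ runs over the primitive conjugacy classes with a nonreal eigenvalue. This product extends meromorphically to $\bC$, and its value at zero is $\tau(F)^2$.
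\end{cor}

The classes in \eqref{eq:euler} are given by units of complex cubic fields. For other groups there may be acyclic bundles that are not of cuspidal type. We do not treat them, nor any other bundle with continuous spectrum.

\subsection{Organisation of the article}
Section \ref{Sec:pre} fixes the setting. Section \ref{Sec:cusp} contains the geometric estimates at infinity, which are used in Section \ref{Sec:RS} to prove Theorem \ref{thm:A}. Theorem \ref{thm:B} is proved in Section \ref{Sec:Fried}, which does not depend on Sections \ref{Sec:cusp} and \ref{Sec:RS}. The corollaries are derived in Section \ref{Sec:arith}.

\subsection{Notation}
The letters $c$ and $C$ denote positive constants that may change from line to line. We write $a\asymp b$ if $ca\le b\le Ca$. The number operator on differential forms is $N$, and $\Trs$ is the supertrace. Parabolic and Levi subgroups of $\bG$ are defined over $\bQ$.

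\section{Preliminary}\label{Sec:pre}
This section collects the standard material that we need. Subsection \ref{sec:sym} concerns the symmetric space, subsection \ref{sec:cuspidal} the first consequences of cuspidality, and subsection \ref{sec:metrics} the two metrics on the determinant line. From now until the end of Section \ref{Sec:Fried}, $\rho$ is cuspidal.

\subsection{The symmetric space}\label{sec:sym}
Let $\theta$ be the Cartan involution and $\fg=\fp\oplus\fk$ the Cartan decomposition. A positive multiple of the Killing form defines the metric of $X$ and a $K$-invariant norm $|\cdot|$ on $\fg$. For $x=gK$ and $v\in\fg$, put $|v|_x=|\Ad(g^{-1})v|$. We normalize the Casimir element $C^\fg$ so that it acts on functions on $X$ as the nonnegative Laplacian.

Let $T\subset K$ be a maximal torus with Lie algebra $\ft$, and let $\fb$ be the centralizer of $\ft$ in $\fp$. Then $H=\exp(\fb)T$ is a fundamental Cartan subgroup of $G$. The fundamental rank $\delta(G)=\dim\fb$ has the parity of $m$, so it is odd.

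Choose an inner product on $V$ for which $\fk$ acts by antisymmetric operators and $\fp$ by symmetric operators. It identifies $V^*$ with the twist of $V$ by $\theta$, so $V$ is isomorphic to that twist. It also defines the metric of $F$, and the induced metric on $\det F$ is flat.

The eigenspaces of $C^\fg$ in $V$ are self-dual, and all our statements are multiplicative under direct sums. We therefore assume that $C^\fg$ acts on $V$ by a scalar $C^V$. Kuga's formula \cite[Chapter II]{BW} gives
\begin{equation}\label{eq:kuga}
\Omega^i(Z,F)=\big(C^\infty(\Gamma\backslash G,\rho)\otimes\Lambda^i\fp^*\otimes V\big)^K,\qquad \Box^Z=C^\fg-C^V.
\end{equation}

\subsection{Cuspidal representations}\label{sec:cuspidal}

\begin{prop}\label{prop:cusp}
The space $L^2(\Gamma\backslash G,\rho)$ consists of cuspidal functions. For every finite dimensional representation $E$ of $K$, the operator $C^\fg$ on $(L^2(\Gamma\backslash G,\rho)\otimes E)^K$ has discrete spectrum, with $\cO(x^{m/2})$ eigenvalues below $x$. The natural maps
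\begin{equation}\label{eq:hodge}
H^\cdot_c(Z,F)\to\ker\Box^Z\to H^\cdot(Z,F)
\end{equation}
are isomorphisms.
\end{prop}
\begin{proof}
Regard a section as a vector valued function on $\ker\rho\backslash G$. Its constant term along $\bU$ is left $\bU(\bR)$-invariant and transforms by $\rho$ under $\Gamma_\bU=\Gamma\cap\bU(\bQ)$. Its values are thus fixed by $\Gamma_\bU$, so they vanish. The bound on the cuspidal spectrum is Donnelly's \cite{Do}.

A unitary representation of a finitely generated nilpotent group without fixed vectors has no cohomology. Since $\Gamma_\bU$ acts unipotently on $V$, we get $H^\cdot(\Gamma_\bU,V\otimes\rho)=0$. By the Hochschild-Serre spectral sequence, $H^\cdot(\Gamma\cap\bP(\bQ),V\otimes\rho)=0$ for every proper parabolic subgroup $\bP$. These are the cohomology groups of the faces of the Borel-Serre boundary \cite{BS}. So the boundary is acyclic, and the composite in \eqref{eq:hodge} is an isomorphism. The second map is injective, because harmonic cusp forms inject into cohomology \cite{Bo81}.
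\end{proof}

\subsection{Ray-Singer and Reidemeister metrics}\label{sec:metrics}
Let $Y$ be $Z$, or a closed manifold of dimension $m$ with a flat Hermitian vector bundle $F$. Put $\chi'=\sum_i(-1)^ii\dim H^i(Y,F)$. Suppose that there is $\e>0$ such that, as $t\to0$,
\begin{equation}\label{eq:expansion}
\Trs\big[Ne^{-t\Box^Y}\big]=\sum_{k=0}^{k_0}a_kt^{-k-1/2}+\cO(t^\e).
\end{equation}
For $Y=Z$, this is proved in Proposition \ref{prop:small} when $\Gamma$ is neat, and in subsection \ref{sec:proof} in general. We can then define
\begin{equation}\label{eq:T}
\log T(Y,F)=-\frac12\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^\infty\Big(\Trs\big[Ne^{-t\Box^Y}\big]-\chi'\Big)t^{s-1}dt .
\end{equation}
We write $T(F)=T(Z,F)$. The Ray-Singer metric on $\det H^\cdot(Y,F)=\bigotimes_i(\det H^i(Y,F))^{(-1)^i}$ is the product of $T(Y,F)$ with the $L^2$-metric.

On a compact triangulated manifold or pair, a flat metric on $\det F$ defines the Reidemeister metric. If $F$ is acyclic, this metric is a positive number $\tau(F)$. We use four classical facts.
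\begin{enumerate}
\item[(R1)] The Reidemeister metric is multiplicative in the exact sequence of a pair \cite{Mi66}.
\item[(R2)] On a closed oriented manifold of even dimension, $\tau(F)=1$ if $F$ is acyclic and $F\simeq\overline F^*$. This follows from the duality theorem of \cite{Mi62}.
\item[(R3)] If $F=L\otimes_\bZ\bC$ is acyclic, then $\tau(F)=\prod_i|H^i(Y,L)|^{(-1)^i}$, see \cite[Section 2]{BV}.
\item[(R4)] On a closed manifold of odd dimension, the Ray-Singer and Reidemeister metrics coincide if the metric on $\det F$ is flat \cite{Mu93}.
\end{enumerate}

\section{Geometry of the cusps}\label{Sec:cusp}
Here and in Section \ref{Sec:RS}, $\Gamma$ is neat. In subsection \ref{sec:height} we construct a height function on $Z$. In subsection \ref{sec:loops} we estimate the number of short loops. In subsection \ref{sec:double} we use the height function to approximate two copies of $Z$ by closed manifolds of bounded curvature.

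\subsection{A height function}\label{sec:height}
Choose a $\Gamma$-stable lattice $\fg_\bZ\subset\fg_\bQ$ that contains the logarithms of all unipotent elements of $\Gamma$. Set
\[
\ell(x)=\min_{v\in\fg_\bZ\setminus0}|v|_x,\qquad \cN(x,r)=\big|\{v\in\fg_\bZ\setminus0:|v|_x\le r\}\big|.
\]

By reduction theory \cite{Bo69}, $Z$ is covered by the images of finitely many Siegel sets. Each is attached to a minimal parabolic subgroup $\bP_0$, with nilradical $\fu_0$, and to a maximal $\bQ$-split torus, with Lie algebra $\fa$. Let $m_\alpha$ be the multiplicity of the root $\alpha$, and let $\alpha_0$ be the highest root. The points of the Siegel set have the form $x=e^AgK$. Here $g$ lies in a fixed compact set, and $A\in\fa$ satisfies $\alpha(A)\ge-C$ for all simple roots $\alpha$. The image of the volume measure under $x\mapsto A$ is at most
\begin{equation}\label{eq:vol}
C\prod_{\alpha>0}e^{-m_\alpha\alpha(A)}dA.
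\end{equation}
If $v=\sum_\alpha v_\alpha$ is the decomposition of $v\in\fg$ under $\fa$, the weight $0$ included, then
\begin{equation}\label{eq:norm}
|v|_x\asymp\max_\alpha e^{-\alpha(A)}|v_\alpha|.
\end{equation}
For $v\in\fg_\bZ$, the components $v_\alpha$ lie in fixed lattices. Hence $\ell(x)\asymp e^{-\alpha_0(A)}$. Moreover, there is $r_0>0$ such that every $v\in\fg_\bZ$ with $|v|_x\le r_0$ belongs to $\fu_0$.

Exhaustion functions without critical points at infinity go back to Raghunathan \cite{Ra} and Harder \cite{Ha}. We need the following version.

\begin{prop}\label{prop:height}
There is a smooth proper function $\hh:Z\to[0,\infty)$ whose covariant derivatives of every positive order are bounded, and such that $|\nabla\hh|\ge c$ on $\{\hh\ge1\}$. For some $s>0$, we have $\hh=s\log(1/\ell)+\cO(1)$.
\end{prop}
\begin{proof}
Take $s>\dim\fg$. Take a smooth nonincreasing function $\chi$ that equals $1$ on $[0,r_0/2]$ and vanishes on $[r_0,\infty)$. Put
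\[
\Phi(x)=\sum_{v\in\fg_\bZ\setminus0}\chi(|v|_x)|v|_x^{-s},\qquad \hh=\log(1+\Phi).
\]
A packing argument gives $\sum_{v\ne0}|v|_x^{-s}\le C\ell(x)^{-s}$, so $1+\Phi\asymp\ell^{-s}$. This proves the last assertion and properness. By homogeneity, the derivatives of positive order of $x\mapsto\log|v|_x$ are bounded independently of $v$. So $|\nabla^k\Phi|\le C_k(1+\Phi)$, which bounds the derivatives of $\hh$.

Let $x$ lie in a Siegel set, and write $x=pK$ with $p\in\bP_0(\bR)$. Choose $A_0\in\fp$ such that $\ad(A_0)$ preserves $\fu_0$ and is positive definite on it. Along the geodesic $pe^{tA_0}K$, the derivative of $\log|v|$ is at most $-c$ for all $v\in\fu_0\setminus0$. Every vector that occurs in $\Phi(x)$ lies in $\fu_0$. Hence $|\nabla\Phi|\ge c\Phi$, and the lower bound on $|\nabla\hh|$ follows.
\end{proof}

For $b\ge1$, set $Z_b=\{\hh\le b\}$. These compact manifolds are diffeomorphic to one another and are deformation retracts of $Z$. The Reidemeister metric of $Z$ is by definition that of $Z_b$.

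\subsection{Short loops}\label{sec:loops}

\begin{prop}\label{prop:loops}
The following statements hold.
\begin{enumerate}
\item We have $\vol\{\hh\ge b\}\le Ce^{-cb}$ and $\cN(x,1)\le Ce^{C\hh(x)}$.
\item For every $x\in X$, there are a proper parabolic subgroup with unipotent radical $\bU$, and generators $u_1,\dots,u_k$ of $\Gamma\cap\bU(\bQ)$, such that $|\log u_i|_x\le Ce^{-c\hh(x)}$. Up to conjugation in $\Gamma$, only finitely many families $(u_i)$ are needed.
\item There is $\e>0$ such that, for all $\beta>0$ and $0<r\le r_0$,
\begin{equation}\label{eq:count}
\int_{\{\hh\le\beta\log(1/r)\}}\cN(z,r)\,dz\le C_\beta\,r^{1+\e}.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
We work in a Siegel set, where $\hh=s\alpha_0(A)+\cO(1)$ and $|A|\le C(1+\hh)$. Statement (1) follows from \eqref{eq:vol} and \eqref{eq:norm}.

There is a simple root $\alpha_1$ with $\alpha_1(A)\ge c\alpha_0(A)-C$. Let $\bU$ be the unipotent radical of the maximal parabolic subgroup attached to $\alpha_1$. Each root $\alpha$ of $\bU$ satisfies $\alpha(A)\ge\alpha_1(A)-C$. Fixing generators of $\Gamma\cap\bU(\bQ)$ and using \eqref{eq:norm}, we get (2).

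For $r\le r_0$, we have $\cN(x,r)\le C\prod_{\alpha>0}(1+re^{\alpha(A)})^{m_\alpha}$. Moreover, $\cN(x,r)=0$ unless $e^{-\alpha_0(A)}\le Cr$. So the contribution of the Siegel set to \eqref{eq:count} is at most
\[
C\int\prod_{\alpha>0}\big(e^{-\alpha(A)}+r\big)^{m_\alpha}dA,
\]
where the integral is over a region with $e^{-\alpha_0(A)}\le Cr$ and $|A|\le C_\beta(1+|\log r|)$. All the factors are bounded. The factor of $\alpha_0$ is $\cO(r)$, and that of $\alpha_1$ is $\cO(r^c)$.

If $\alpha_1=\alpha_0$, the root system is $A_1$. Then $m_{\alpha_0}\ge2$, since otherwise $\bG=\SL_2$ and $m$ would be even. In all cases the integrand is $\cO(r^{1+c})$, and (3) follows.
\end{proof}

\subsection{Closed approximations}\label{sec:double}
Fix a smooth nondecreasing function $\psi$ that vanishes on $(-\infty,-1]$ and equals $1+t$ for $t\ge-1/2$. For $b\ge2$, set
\begin{equation}
D_b=\big\{(z,y)\in Z\times\bR:\ y^2+\psi(\hh(z)-b)=1\big\}.
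\end{equation}
This closed manifold is the double of $Z_b$. We give it the induced metric, and pull back $F$, $\hh$, $\cN$ and $|\cdot|_x$ from $Z$. Over $\{\hh\le b-1\}$, it consists of two isometric copies of that set.

From now on, $Y$ denotes $Z$ or one of the $D_b$, and $\widetilde Y$ its cover with group $\Gamma$. Thus $\widetilde Y$ is $X$ or a hypersurface in $X\times\bR$. \emph{All constants are independent of $Y$.} We equip $V$, viewed as a bundle on $\widetilde Y$, with the metric connection pulled back from the invariant connection on $G\times_KV$.

\begin{prop}\label{prop:double}
The following statements hold.
\begin{enumerate}
\item The manifolds $\widetilde Y$, with their bundles, have uniformly bounded geometry.
\item The estimates of Proposition \ref{prop:loops} hold on $Y$.
\item There is $\delta_0>0$ with the following property. Let $x\in\widetilde Y$, $\gamma\in\Gamma$ and $\delta=d(x,\gamma x)$. If $\delta\le\delta_0$, then $\gamma$ is unipotent. If $\gamma$ is unipotent and one of $\delta$ and $|\log\gamma|_x$ is at most $\delta_0$, then $\delta\asymp|\log\gamma|_x$. In that case, the action of $\gamma$ on $T\widetilde Y$ and on $V$ differs by $\cO(\delta)$ from parallel transport along the shortest geodesic.
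\end{enumerate}
\end{prop}
\begin{proof}
The function defining $D_b$ has bounded derivatives near $D_b$. Its gradient on $D_b$ is bounded below, because either $y^2\ge1/2$, or $\psi'=1$ and $|\nabla\hh|\ge c$. So $\widetilde D_b$ is, near each of its points, a graph of uniform size with bounded derivatives. This proves (1).

It also shows that the part of $\widetilde D_b$ above a unit ball of $X$ has bounded volume. On such a ball, $\hh$ varies by $\cO(1)$ and each $|v|_x$ varies by a bounded factor. Statement (2) follows.

At small scales, the distances of $\widetilde D_b$ and of $X\times\bR$ are comparable, and their parallel transports agree to first order. So it is enough to prove (3) on $X$. The singular values of $\Ad(\gamma)$ for $|\cdot|_x$ are $e^{\cO(\delta)}$, and their product is $1$. The characteristic polynomial of $\Ad(\gamma)$ is integral. For small $\delta$, Kronecker's theorem shows that its eigenvalues are roots of unity. As $\Gamma$ is neat, $\gamma$ is unipotent.

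Putting $\Ad(\gamma)$ in triangular form in an orthonormal basis, we obtain for the Hilbert-Schmidt norm
\[
\|\Ad(\gamma)-1\|^2=\|\Ad(\gamma)\|^2-\dim\fg=\cO(\delta^2).
\]
Hence $|\log\gamma|_x=\cO(\delta)$. The remaining assertions hold for $\exp(v)$ whenever $|v|_x$ is small.
\end{proof}

\section{Ray-Singer metric in finite volume}\label{Sec:RS}
We prove Theorem \ref{thm:A} by letting $b\to\infty$ in M\"uller's theorem for $D_b$. Subsection \ref{sec:decay} shows that the heat kernel is negligible deep in the cusps. Subsection \ref{sec:small} gives a small time expansion that is uniform in $Y$. The limit is taken in subsection \ref{sec:CM}.

\subsection{Decay of the heat kernel}\label{sec:decay}
Let $\nabla$ be the metric connection on the bundles $(T^*Y)^{\otimes j}\otimes\Lambda^\cdot(T^*Y)\otimes F$.

\begin{lem}\label{lem:hardy}
There is $c>0$ such that compactly supported smooth sections of these bundles satisfy
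\begin{equation}\label{eq:hardy}
\|e^{c\hh}s\|_{L^2}\le C_j\big(\|s\|_{L^2}+\|\nabla s\|_{L^2}\big).
\end{equation}
\end{lem}
\begin{proof}
Let $x\in\widetilde Y$ with $\hh(x)$ large. Take $u_1,\dots,u_k$ as in Proposition \ref{prop:loops} (2), and put $\delta=e^{-c\hh(x)}$. Let $x'\in B(x,\delta_0)$. By Proposition \ref{prop:double} (3), the geodesic $[x',u_ix']$ has length $\cO(\delta)$, and it projects to a loop with holonomy $(1+\cO(\delta))\otimes\rho(u_i)^{-1}$. The $\rho(u_i)$ have no common fixed vector. So, for small $\delta$,
\[
|s(x')|\le C\sum_i\int_{[x',u_ix']}|\nabla s|.
\]
The map that sends $x'$ to the point dividing $[x',u_ix']$ in a given ratio is $C^1$-close to the identity. Hence
\[
e^{2c\hh(x)}\int_{B(x,\delta_0)}|s|^2\le C\int_{B(x,2\delta_0)}|\nabla s|^2 .
\]
We integrate this over $x\in Y$. Since $\hh$ is Lipschitz and balls of fixed radius in $\widetilde Y$ have comparable volumes, \eqref{eq:hardy} follows.
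\end{proof}

\begin{prop}\label{prop:decay}
There are $c,C>0$ such that, for every odd $k\ge1$ and $0<t\le1$,
\begin{equation}\label{eq:decay}
\Tr\big[e^{-t\Box^Y}(x,x)\big]\le C_k\,t^{-m-k}e^{2(C-ck)\hh(x)}.
\end{equation}
\end{prop}
\begin{proof}
Apply \eqref{eq:hardy} to $e^{c(k-1)\hh}\nabla^js$ and iterate. Together with the elliptic estimates, which are uniform by bounded geometry, this gives
\[
\sum_{j\le m}\|e^{ck\hh}\nabla^js\|_{L^2}\le C_k\|(1+\Box^Y)^{(m+k)/2}s\|_{L^2}.
\]
A ball of small fixed radius around $x$ in $\widetilde Y$ covers its image in $Y$ at most $Ce^{C\hh(x)}$ times. So the Sobolev inequality on $\widetilde Y$ gives
\[
|s(x)|\le C_ke^{(C-ck)\hh(x)}\|(1+\Box^Y)^{(m+k)/2}s\|_{L^2}.
\]
Taking for $s$ the image of a unit vector under $e^{-t\Box^Y/2}$, we get \eqref{eq:decay}.
\end{proof}

\subsection{The supertrace at small time}\label{sec:small}
Let $\widetilde p_t$ be the heat kernel of $\widetilde Y$. For $\gamma\in\Gamma$, put
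\[
q_t^\gamma(x)=\Trs\big[N\gamma\,\widetilde p_t(\gamma^{-1}x,x)\big].
\]
Then $\Trs[Ne^{-t\Box^Y}(x,x)]=\sum_{\gamma\in\Gamma}q_t^\gamma(x)$.

\begin{lem}\label{lem:getzler}
If $d(x,\gamma x)\le\delta_0$ and $t\le1$, then $|q_t^\gamma(x)|\le Ct^{-1/2}$. Moreover,
\[
q_t^1(x)=\kappa(x)t^{-1/2}+\cO(t^{1/2}),
\]
where $\kappa$ is bounded and depends only on the local geometry at $x$.
\end{lem}
\begin{proof}
The algebra $\mathrm{End}(\Lambda^\cdot T_x^*Y)$ is generated by the $2m$ Clifford variables $c_i,\widehat c_i$. The supertrace vanishes on monomials of degree less than $2m$, and $N$ has degree at most $2$. By \cite[Theorem 4.13]{BZ}, $\Box=\nabla^*\nabla+E$, where $E$ has degree at most $4$.

Use normal coordinates $y$ at $x$, and trivialize the bundles by radial parallel transport. The connection form then has degree at most $2$ and vanishes at $y=0$. Let $\mathcal F_j$ be the space of matrix valued functions whose component of degree $q$ vanishes at $0$ to order at least $(q-j)/2$, for every $q$. Then $\Box$ maps $\mathcal F_j$ into $\mathcal F_{j+4}$.

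By \cite[Section 2.5]{BGV}, for large $k$ and uniformly in $|y|\le\delta_0$,
\[
\widetilde p_t(y,x)=(4\pi t)^{-m/2}e^{-|y|^2/4t}\sum_{i\le k}t^i\Theta_i(y)+\cO(t).
\]
Here $\Theta_0$ is scalar. Up to scalar factors, $\Theta_i$ is obtained from $\Box\Theta_{i-1}$ by a radial integration. So $\Theta_i\in\mathcal F_{4i}$, with uniform bounds. Hence the component of degree $q$ of $t^i\Theta_i(y)$ is $\cO((\sqrt t+|y|)^{q/2})$.

Now take $y=\gamma^{-1}x$, and put $\delta=|y|$. By Proposition \ref{prop:double} (3), $\gamma$ acts in our trivialization by a unitary operator on $F$, and by a rotation of size $\cO(\delta)$ on $T_x^*Y$. On $\Lambda^\cdot T_x^*Y$, this rotation is the exponential of an element of degree $2$ and size $\cO(\delta)$. Its component of degree $q$ is thus $\cO(\delta^{q/2})$.

For the supertrace not to vanish, the rotation and $\Theta_i$ must supply at least $2m-2$ Clifford variables. Therefore
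\[
|q_t^\gamma(x)|\le Ct^{-m/2}(\sqrt t+\delta)^{m-1}e^{-\delta^2/4t}+Ct\le Ct^{-1/2}.
\]
For $\gamma=1$, only the terms with $4i\ge2m-2$ contribute, which gives the last assertion.
\end{proof}

\begin{prop}\label{prop:small}
There is $\e>0$ such that, uniformly in $Y$ and $0<t\le1$,
\begin{equation}\label{eq:small}
\Trs\big[Ne^{-t\Box^Y}\big]=t^{-1/2}\int_Y\kappa+\cO(t^\e).
\end{equation}
\end{prop}
\begin{proof}
Fix $\beta$ large. By \eqref{eq:decay} with $k$ large, and by the volume estimate of Proposition \ref{prop:loops} (1), the region $\hh>\beta\log(1/t)$ contributes $\cO(t)$ to both sides of \eqref{eq:small}. On the complementary region, the term $\gamma=1$ is given by Lemma \ref{lem:getzler}.

Put $r=t^{(1-\e')/2}$, with $\e'>0$ small. We have $|\widetilde p_t(x,x')|\le Ct^{-m/2}e^{-d(x,x')^2/Ct}$. At most $Ce^{Cd+C\hh(x)}$ elements of $\Gamma$ move $x$ by at most $d$, and $e^{\hh(x)}\le t^{-\beta}$ on our region. So the elements with $d(x,\gamma x)>r$ contribute $\cO(t)$.

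The other elements $\gamma\ne1$ number at most $\cN(x,Cr)$, and each contributes $\cO(t^{-1/2})$. By \eqref{eq:count}, their total contribution is $\cO(t^{-1/2}r^{1+\e})$. For small $\e'$, this is a positive power of $t$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:A}}\label{sec:CM}
\emph{Step 1. The combinatorial side.} By Proposition \ref{prop:cusp}, the map $H^\cdot(Z_b,\partial Z_b,F)\to H^\cdot(Z_b,F)$ is an isomorphism. So $F$ is acyclic on $\partial Z_b$. As $F\simeq\overline F^*$, its torsion there is $1$ by (R2). Extension by zero from the two halves of $D_b$ gives an isomorphism
\begin{equation}\label{eq:two}
H^\cdot(Z,F)\oplus H^\cdot(Z,F)\simeq H^\cdot(D_b,F).
\end{equation}
Apply (R1) to the pairs $(Z_b,\partial Z_b)$ and $(D_b,\partial Z_b)$. It shows that, under \eqref{eq:two}, the Reidemeister metric of $D_b$ is the tensor square of that of $Z$. By (R4), it is enough to prove that the Ray-Singer metric of $D_b$ converges to the tensor square of that of $Z$.

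\emph{Step 2. The spectra.} Fix $t\in(0,1]$. The function $\hh$ is Lipschitz, so finite propagation speed \cite{CGT} has the following consequence. Over a compact subset of $Z$, the heat kernel of $D_b$ converges to that of $Z$ on each of the two sheets, and to zero between the sheets. By \eqref{eq:decay} and dominated convergence, in each degree,
\[
\Tr\big[e^{-t\Box^{D_b}}\big]\to2\Tr\big[e^{-t\Box^Z}\big].
\]
Hence the eigenvalues of $\Box^{D_b}$ converge to those of $\Box^Z$, with doubled multiplicities. By \eqref{eq:hodge} and \eqref{eq:two}, the kernel of $\Box^{D_b}$ has twice the dimension of that of $\Box^Z$. So the nonzero eigenvalues of $\Box^{D_b}$ are bounded below, uniformly for large $b$.

\emph{Step 3. The analytic torsions.} Put $\kappa_Y=\int_Y\kappa$ and $S_Y(t)=\Trs[Ne^{-t\Box^Y}]$. By \eqref{eq:T} and \eqref{eq:small},
\[
2\log T(Y,F)=-\int_0^1\big(S_Y(t)-\kappa_Yt^{-1/2}\big)\frac{dt}t-\int_1^\infty\big(S_Y(t)-\chi'\big)\frac{dt}t+2\kappa_Y-\Gamma'(1)\chi'.
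\]
Since $\kappa$ is local and bounded, $\kappa_{D_b}\to2\kappa_Z$. The first integrand is dominated by means of \eqref{eq:small}, and the second by means of the spectral gap. So $T(D_b,F)\to T(F)^2$.

\emph{Step 4. The $L^2$-metrics.} Represent a basis of $H^\cdot(Z,F)$ by compactly supported closed forms. For large $b$, place a copy of each form on each sheet of $D_b$. If $\omega,\omega'$ are two of the resulting forms, the inner product of their harmonic projections is
\[
\lim_{t\to\infty}\langle e^{-t\Box^{D_b}}\omega,\omega'\rangle.
\]
By Step 2, this limit is uniform in $b$. For fixed $t$, as $b\to\infty$, the inner product converges to the corresponding one on $Z$ if the forms lie on the same sheet, and to zero otherwise. Thus the $L^2$-metrics converge under \eqref{eq:two}. With Steps 1 and 3, this proves Theorem \ref{thm:A}. \qed

\section{Analytic torsion and dynamical zeta function}\label{Sec:Fried}
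We now prove Theorem \ref{thm:B}, and $\Gamma$ is allowed to have torsion. Subsection \ref{sec:geod} deals with closed geodesics and settles the case $\delta(G)\ne1$. In subsections \ref{sec:virt} and \ref{sec:orb}, we introduce the test functions and study their orbital integrals. The trace formula is proved in subsection \ref{sec:TF}, and is applied to Selberg zeta functions in subsection \ref{sec:selberg}. The proof is completed in subsection \ref{sec:proof}.

\subsection{Closed geodesics}\label{sec:geod}
A semisimple element $\gamma\in G$ is conjugate to some $e^ak$, with $a\in\fp$, $k\in K$ and $\Ad(k)a=a$. Put $l_\gamma=|a|$. Let $Z(\gamma)$ be the centralizer of $\gamma$. Its symmetric space $X(\gamma)\subset X$ is the set of points that $\gamma$ moves by $l_\gamma$. The Haar measures on $G$ and $Z(\gamma)$ are defined by the Riemannian volumes of $X$ and $X(\gamma)$, the maximal compact subgroups having volume $1$. For $\gamma\in\Gamma$, put $v_\gamma=\vol((\Gamma\cap Z(\gamma))\backslash Z(\gamma))$.

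If $l_\gamma>0$, then $X(\gamma)=\bR\times X^\perp(\gamma)$, and $\gamma$ translates along the first factor. The Euler form of $X^\perp(\gamma)$ is a constant $e_\gamma$ times the Riemannian density, and $e_\gamma$ is bounded. The weight of $[\gamma]\in[\Gamma_+]$ is
\begin{equation}\label{eq:chi}
\chi_{[\gamma]}=\frac{v_\gamma e_\gamma}{l_\gamma},
\end{equation}
understood as $0$ when $e_\gamma=0$. By \cite[Proposition 5.9]{SY}, this is the weight described in the Introduction, and $e_\gamma=0$ unless $\delta(G)=1$ and $\gamma$ is conjugate into $H$. The lengths $l_\gamma$, for $[\gamma]\in[\Gamma_+]$, are bounded below, since characteristic polynomials are integral.

Suppose that $\delta(G)\ge3$. Then $R_F\equiv1$. For $k\in T$, the polynomial $\det(1-xk)|_\fp$ has a multiple zero at $x=1$. So the virtual representation $\sum_i(-1)^ii\Lambda^i\fp^*$ of $K$ is zero. By \eqref{eq:kuga}, $\Trs[Ne^{-t\Box^Z}]=0$, and $T(F)=1$. Theorem \ref{thm:B} thus holds with $C_F=1$ and $r_F=0$.

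\emph{In the rest of this section, $\delta(G)=1$.} Recall that a semisimple $\gamma\in\bG(\bQ)$ is $\bQ$-elliptic if the center of its centralizer is $\bQ$-anisotropic. For $\gamma\in\Gamma$, this is equivalent to $v_\gamma<\infty$.

\begin{lem}\label{lem:levi}
Let $\bL\ne\bG$ be a Levi subgroup. Let $\gamma\in\bL(\bQ)$ be semisimple with $l_\gamma>0$, and assume that its eigenvalues are algebraic units. Then no Cartan subgroup of $\bL(\bR)$ containing $\gamma$ is conjugate to $H$ in $G$. In particular, if $[\gamma]\in[\Gamma_+]$ and $e_\gamma\ne0$, then $\gamma$ is $\bQ$-elliptic.
\end{lem}
\begin{proof}
Such a Cartan subgroup would contain the $\bQ$-split center of $\bL$. Its split part has dimension one, so it would be that center. The hyperbolic part of $\gamma$ would then be a nontrivial element of this center. Hence $|\xi(\gamma)|\ne1$ for some rational character $\xi$ of $\bL$. This is impossible, since $\xi(\gamma)$ is a unit and a rational number.

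If $\gamma$ is not $\bQ$-elliptic, its centralizer lies in a proper Levi subgroup. This gives the last assertion.
\end{proof}

\begin{prop}\label{prop:growth}
We have $\sum_{l_\gamma\le x}|\chi_{[\gamma]}|\le Ce^{Cx}$.
\end{prop}
\begin{proof}
Put $\varphi(g)=\|\Ad(g)\|^{-s}$, with the Hilbert-Schmidt norm. For large $s$, all the invariant derivatives of $\varphi$ are integrable. Finis and Lapid \cite{FL} proved that the $\bQ$-elliptic part of the trace formula converges absolutely for such functions. Thus
\[
\sum_{[\gamma]\ \bQ\text{-elliptic}}v_\gamma\int_{Z(\gamma)\backslash G}\varphi(g^{-1}\gamma g)\,dg<\infty.
\]
The points within distance $1$ of $X(\gamma)$ are moved by at most $l_\gamma+2$. As the curvature of $X$ is nonpositive, the integral is therefore at least $ce^{-Cl_\gamma}$. We conclude by \eqref{eq:chi} and Lemma \ref{lem:levi}.
\end{proof}

\subsection{Auxiliary virtual representations of $K$}\label{sec:virt}
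Identify $\fb$ isometrically with $\bR$. The centralizer of $\fb$ in $\fg$ is $\fb\oplus\fm$, with $\fm=\fp_\fm\oplus\fk_\fm$. Let $M$ be the connected subgroup with Lie algebra $\fm$. It has $T$ as a Cartan subgroup. By \cite[Section 6]{Sh18}, we have $\fg=\fb\oplus\fm\oplus\fn\oplus\overline\fn$, where $\fn$ has even dimension and $a\in\fb$ acts on $\fn$ by a scalar $\alpha a$, $\alpha>0$. As a representation of $T$, $\fp\simeq\fb\oplus\fp_\fm\oplus\fn$.

Put $\varrho=\frac12\alpha\dim\fn$. For $h=e^ak\in H$, set
\begin{equation}
D(h)=\big|\det(1-\Ad(h))|_{\fn\oplus\overline\fn}\big|^{1/2}=e^{\varrho a}\det(1-h)|_{\fn^*}.
\end{equation}
For $\lambda\in\bR$, let $\eta_\lambda$ be the virtual real representation of $M$ on the part of $\sum_q(-1)^q\Lambda^q\fn^*\otimes V$ where $\fb$ acts with weight $\lambda-\varrho$. Only finitely many $\eta_\lambda$ are nonzero, and
\begin{equation}\label{eq:char}
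\Tr^V[h]\,D(h)=\sum_\lambda e^{\lambda a}\Tr[\eta_\lambda(k)].
\end{equation}
The left-hand side is invariant under $\theta$, and under the normalizer of $T$ in $K$, which acts on $\fb$ by $\pm1$. Hence $\eta_\lambda=\eta_{-\lambda}$, and the character of $\eta_\lambda$ on $T$ is invariant under the Weyl group of $K$.

As $K$ is connected, there is a virtual representation $\widehat\eta_\lambda$ of $K$ whose character on $T$ is $\det(1-k)|_{\fp_\fm}\Tr[\eta_\lambda(k)]$. The character of $\sum_i(-1)^{i-1}i\Lambda^i\fp^*$ on $T$ is $\det(1-k)|_{\fp_\fm\oplus\fn}$. So \eqref{eq:char} with $a=0$ gives
\begin{equation}\label{eq:sum}
\sum_i(-1)^{i-1}i\,\Lambda^i\fp^*\otimes V=\sum_\lambda\widehat\eta_\lambda .
\end{equation}

Let $\Delta_M$ be the Weyl denominator of $(\fm,\ft)$. Then $\Delta_G=D\Delta_M$ is the Weyl denominator of $G$ on $H$. Multiplying \eqref{eq:char} by $\Delta_M$ and using the Weyl character formula, we obtain the following fact.
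\begin{equation}\label{eq:weights}
\parbox{0.82\textwidth}{If $\xi\in\sqrt{-1}\ft^*$ is a weight of $\Delta_M\Tr[\eta_\lambda]$, then $(\lambda,\xi)$ and $(-\lambda,\xi)$ represent infinitesimal characters of irreducible constituents of $V\otimes\bC$.}
\end{equation}
In particular, $\lambda^2+|\xi|^2$ is determined by $C^V$. So the Casimir of $\fm$ acts by the same scalar on all the constituents of $\eta_\lambda$.

\subsection{Orbital integrals}\label{sec:orb}
Put $A_\lambda=C^\fg-C^V-\lambda^2$, acting on the $\bZ_2$-graded bundle associated with $\widehat\eta_\lambda$. Let $\phi$ be an even function such that
\[
\widehat\phi(a)=\frac1{2\pi}\int_\bR\phi(\nu)e^{-ia\nu}d\nu
\]
is smooth with compact support. By finite propagation speed, the operator $\phi(\sqrt{A_\lambda})$ on $X$ is the convolution with a smooth compactly supported kernel on $G$. Let $f_\phi\in C_c^\infty(G)$ be the supertrace of that kernel. It depends continuously on $\widehat\phi$. If $\pi$ is an irreducible unitary representation of $G$, on which $C^\fg$ acts by $C^\pi$, then
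\begin{equation}\label{eq:trpi}
\Tr[\pi(f_\phi)]=\dim(\pi\otimes\widehat\eta_\lambda)^K\,\phi\big(\sqrt{C^\pi-C^V-\lambda^2}\big).
\end{equation}
We write $O_\gamma$ for the orbital integral at $\gamma$.

\begin{prop}\label{prop:semi}
Let $\gamma\in G$ be semisimple with $l_\gamma>0$. If $\gamma$ is not conjugate into $H$, then $O_\gamma(f_\phi)=0$. If $\gamma=e^ak\in H$, then
\begin{equation}\label{eq:orb}
O_\gamma(f_\phi)=e_\gamma\frac{\Tr[\eta_\lambda(k)]}{D(\gamma)}\,\widehat\phi(a).
\end{equation}
For regular $\gamma\in H$, we have $e_\gamma=1$.
\end{prop}
\begin{proof}
For $\phi(\nu)=e^{-t\nu^2}$, this is Shen's evaluation of Bismut's formula, see \cite[Theorem 7.3]{Sh18} and \cite[Theorem 5.15]{SY}. That theorem applies to a real representation $\eta$ of $M$ that extends to the compact form of $M$, has scalar Casimir, and whose character on $T$ comes from a real virtual representation of $K$.

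Write $\eta_\lambda=\eta^+-\eta^-$, where $\eta^\pm$ have no common constituent. Each $\eta^\pm$ is invariant under the normalizer of $T$ in $K$. Its constituents occur in the algebraic representation $\Lambda^\cdot\fn^*\otimes V$. So $2\eta^\pm$ satisfies the three conditions.

The theorem concerns the heat kernel of $C^\fg+\sigma_\eta$. By \cite[Proposition 6.13]{Sh18}, $\sigma_\eta$ is the difference between $|\xi|^2$ and the squared norm of half the sum of the positive roots of $\fg$, with $\xi$ as in \eqref{eq:weights}. Thus $\sigma_\eta=-C^V-\lambda^2$, as required.

Both sides of \eqref{eq:orb} are even distributions in $\widehat\phi$ of at most exponential growth, see \cite[Chapters 4 and 6]{B11}. Such a distribution is determined by its values on the Gaussians $e^{-a^2/4t}$, $t>0$. This proves the general case.
\end{proof}

The next lemma disposes of the elements that are not semisimple. For Euler-Poincar\'e functions, a vanishing theorem of this kind is due to Arthur \cite{A89}.

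\begin{lem}\label{lem:unip}
Let $\bL$ be a Levi subgroup of $\bG$, possibly $\bG$ itself, and let $\varphi\in C_c^\infty(\bL(\bR))$. Let $\gamma=su$ be the Jordan decomposition of an element of $\bL(\bR)$. Assume that, on every Cartan subgroup of $\bL(\bR)$ containing $s$, the function $h\mapsto O_h(\varphi)$ of the regular element $h$ extends smoothly to a neighborhood of $s$.
\begin{enumerate}
\item If $u\ne1$, then $O_\gamma(\varphi)=0$.
\item If all these extensions vanish near $s$, then $O_\gamma(\varphi)=0$ for any $u$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\fz$ be the Lie algebra of the centralizer of $s$ in $\bL(\bR)$. Harish-Chandra's descent gives $\varphi'\in C_c^\infty(\fz)$ such that $O_{se^v}(\varphi)=O_v(\varphi')$ for $v$ in an invariant star-shaped neighborhood $\mathcal U$ of the nilpotent cone. Let $\mu$ be the orbital integral at $\log u$, and let $2d$ be the dimension of the orbit of $\log u$. Then $\mu$ is an invariant distribution on $\fz$ \cite{RR}, and $\mu(\varphi'(t\,\cdot))=t^{-d}\mu(\varphi')$.

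We use a theorem of Bouaziz \cite{Bou}: every invariant distribution on $\fz$ is a continuous linear form in the regular orbital integrals. Here the orbital integrals are multiplied by the square root of the absolute value of the discriminant, and they are assumed to be supported in a fixed set that is compact modulo conjugation. The topology is that of uniform convergence of all derivatives on the regular sets of the Cartan subalgebras.

Take an invariant smooth function $\chi$, equal to $1$ near the nilpotent cone, whose support lies in $\mathcal U$ and is compact modulo conjugation. For $0<t\le1$, put $\varphi_t(v)=\chi(v)\varphi'(tv)$. Then $O_v(\varphi_t)=\chi(v)O_{tv}(\varphi')$.

If the support of $\chi$ is small enough, our assumption shows that these functions stay bounded, with all their derivatives, as $t\to0$. So $\mu(\varphi_t)=t^{-d}\mu(\varphi')$ is bounded, which proves (1). In case (2), all the regular orbital integrals of $\varphi_1$ vanish, so $\mu(\varphi')=\mu(\varphi_1)=0$.
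\end{proof}

\subsection{The trace formula}\label{sec:TF}
Let $A_\lambda^Z$ denote the operator $A_\lambda$ on $(L^2(\Gamma\backslash G,\rho)\otimes\widehat\eta_\lambda)^K$. If $[\gamma]\in[\Gamma_+]$ is conjugate in $G$ to $h=e^ak\in H$, put
\begin{equation}
c_{\lambda,\gamma}=\Tr[\rho(\gamma)]\,\chi_{[\gamma]}\frac{\Tr[\eta_\lambda(k)]}{D(h)}.
\end{equation}
Otherwise put $c_{\lambda,\gamma}=0$. As $D(h)\ge c$, Proposition \ref{prop:growth} gives $\sum_{l_\gamma\le x}|c_{\lambda,\gamma}|\le Ce^{Cx}$.

\begin{thm}\label{thm:TF}
There is an even polynomial $p_\lambda$ such that, for all $\phi$ as in subsection \ref{sec:orb} and for $\phi(\nu)=e^{-t\nu^2}$,
\begin{equation}\label{eq:TF}
\Trs\Big[\phi\Big(\sqrt{A_\lambda^Z}\Big)\Big]=\int_\bR\phi(\nu)p_\lambda(\nu)\,d\nu+\sum_{[\gamma]\in[\Gamma_+]}c_{\lambda,\gamma}\,l_\gamma\,\widehat\phi(l_\gamma).
\end{equation}
\end{thm}
\begin{proof}
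\emph{Step 1. The adelic test function.} By strong approximation, $\rho$ extends continuously to $K_f$. Let $f^\infty$ be the function on $\bG(\bA_f)$ that equals $\vol(K_f)^{-1}\Tr[\rho]$ on $K_f$ and vanishes elsewhere. Put $f=f_\phi\otimes f^\infty$. For the unipotent radical $\bU$ of a proper parabolic subgroup, and for $g,g'\in\bG(\bA_f)$, we claim that
\begin{equation}\label{eq:const}
\int_{\bU(\bA_f)}f^\infty(gug')\,du=0.
\end{equation}
Indeed, $g'\in\bG(\bQ)K_f$, so after conjugating $\bU$ we may assume that $g'\in K_f$. The integrand is then supported on at most one coset of $K_f\cap\bU(\bA_f)$. This group is the closure of $\Gamma\cap\bU(\bQ)$, so the average of $\rho$ over it is zero.

By \eqref{eq:const}, every term attached to a proper parabolic subgroup in Arthur's truncated kernel \cite[Sections 6 and 10]{A05} vanishes identically. The operator defined by $f$ takes values in cusp forms and is of trace class. So the left-hand side of \eqref{eq:TF} is $\sum_\fo J_\fo(f)$, where
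\begin{equation}\label{eq:Jo}
J_\fo(f)=\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma\cap\fo}\Tr[\rho(\gamma)]f_\phi(g^{-1}\gamma g)\,dg .
\end{equation}
Here $\fo$ runs over the classes of elements of $\bG(\bQ)$ with conjugate semisimple parts. If the support of $\widehat\phi$ stays in a bounded set, only finitely many $\fo$ contribute \cite[Lemma 9.1]{A86}.

By \eqref{eq:Jo}, we may assume that $\fo$ meets $\Gamma$. The eigenvalues of its elements are then algebraic units. Let $l_\fo$ be the length of their semisimple parts.

\emph{Step 2. Reduction to invariant orbital integrals.} Arthur's fine expansion \cite[Theorem 8.1]{A86} expresses $J_\fo(f)$ as a finite linear combination of weighted orbital integrals $J_\bL(\gamma,f)$. Here $\bL$ is a Levi subgroup, $\gamma\in\bL(\bQ)\cap\fo$, and the coefficients do not depend on $\phi$. By \cite[Theorem 8.2]{A86}, the term with $\bL=\bG$ and $\gamma$ semisimple is zero unless $\gamma$ is $\bQ$-elliptic. In the latter case, it is the contribution of the $\bG(\bQ)$-conjugacy class of $\gamma$ to \eqref{eq:Jo}, namely
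\begin{equation}\label{eq:ell}
\sum_{[\gamma']}\Tr[\rho(\gamma')]\,v_{\gamma'}\,O_{\gamma'}(f_\phi).
\end{equation}
The sum is over the conjugacy classes of $\Gamma$ contained in that class.

The splitting formula \cite[Section 18]{A05} writes $J_\bL(\gamma,f)$ as a sum over pairs of Levi subgroups $\bL_1,\bL_2\supset\bL$. Each term is the product of a weighted orbital integral of a constant term of $f_\phi$ on $\bL_1$ with one of a constant term of $f^\infty$ on $\bL_2$. By \eqref{eq:const}, only $\bL_2=\bG$ can occur, and this forces $\bL_1=\bL$. Consequently,
\begin{equation}\label{eq:split}
J_\bL(\gamma,f)=c(\bL,\gamma)\,O_\gamma(f_{\phi,\bP}).
\end{equation}
Here $c(\bL,\gamma)$ does not depend on $\phi$. The function $f_{\phi,\bP}\in C_c^\infty(\bL(\bR))$ is the constant term of $f_\phi$ along a parabolic subgroup $\bP$ with Levi component $\bL$. At an element that is regular in $G$, the orbital integrals of $f_{\phi,\bP}$ and of $f_\phi$ differ by a nonzero discriminant factor.

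\emph{Step 3. The classes with $l_\fo>0$.} Let $s$ be the semisimple part of $\gamma$. Suppose first that $\bL\ne\bG$. By Lemma \ref{lem:levi} and Proposition \ref{prop:semi}, the regular orbital integrals of $f_{\phi,\bP}$ vanish on every Cartan subgroup of $\bL(\bR)$ containing $s$. So \eqref{eq:split} is zero by Lemma \ref{lem:unip} (2).

Suppose now that $\bL=\bG$. The function $D$ is smooth and positive where $a\ne0$. By Proposition \ref{prop:semi}, the regular orbital integrals of $f_\phi$ are therefore smooth near $s$, on every Cartan subgroup. By Lemma \ref{lem:unip} (1), \eqref{eq:split} is zero unless $\gamma=s$.

Thus only the terms \eqref{eq:ell} remain. By \eqref{eq:chi}, \eqref{eq:orb} and Lemma \ref{lem:levi}, they add up to the second term of \eqref{eq:TF}.

\emph{Step 4. The classes with $l_\fo=0$.} Suppose that $\widehat\phi$ vanishes near $0$. By Proposition \ref{prop:semi}, the regular orbital integrals of $f_\phi$ vanish near any semisimple element of length zero. The same then holds for $f_{\phi,\bP}$. By \eqref{eq:split} and Lemma \ref{lem:unip} (2), $J_\fo(f)=0$.

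Hence $\widehat\phi\mapsto J_\fo(f)$ is an even distribution on $\bR$ supported at $0$. By Step 1, only finitely many of these distributions are nonzero. Their sum is a linear combination of derivatives of even order of the Dirac mass. This is the first term of \eqref{eq:TF}.

The formula extends to Gaussians by cutting off $\widehat\phi$. Indeed, the spectrum grows polynomially and the sum over $[\gamma]$ grows at most exponentially.
\end{proof}

\subsection{Selberg zeta functions}\label{sec:selberg}
For $\Re s\gg1$, set
\begin{equation}
\cZ_\lambda(s)=\exp\Big(-\sum_{[\gamma]\in[\Gamma_+]}c_{\lambda,\gamma}e^{-sl_\gamma}\Big).
\end{equation}
By \eqref{eq:TF}, the supertrace of $e^{-tA^Z_\lambda}$ has an asymptotic expansion in half-integral powers of $t$. We can therefore form the graded zeta regularized determinant
\begin{equation}
\mathcal D_\lambda(z)={\det}_{\rm gr}\big(A^Z_\lambda+\lambda^2+z\big).
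\end{equation}
As in \cite{Vo}, it is meromorphic on $\bC$. Its order at $z$ is the graded multiplicity of $-z$ as an eigenvalue of $C^\fg-C^V$.

\begin{thm}\label{thm:selberg}
The function $\cZ_\lambda$ extends meromorphically to $\bC$. There is an odd polynomial $P_\lambda$, with $P_{-\lambda}=P_\lambda$, such that
\begin{equation}\label{eq:det}
\cZ_\lambda(s)=\mathcal D_\lambda(s^2-\lambda^2)\,e^{P_\lambda(s)}.
\end{equation}
\end{thm}
\begin{proof}
Let $s\gg1$. Multiply \eqref{eq:TF} for $\phi(\nu)=e^{-t\nu^2}$ by $e^{-ts^2}$, and take the Mellin transform in $t$. Since
\[
\int_0^\infty\frac{l}{\sqrt{4\pi t}}\,e^{-l^2/4t-ts^2}\frac{dt}t=e^{-sl},
\]
the sum over $[\gamma]$ contributes $\log\cZ_\lambda(s)$ to $\log{\det}_{\rm gr}(A_\lambda^Z+s^2)$. A monomial $\nu^{2k}$ in $p_\lambda$ contributes
\[
-\Gamma(k+\tfrac12)\Gamma(-k-\tfrac12)\,s^{2k+1},
\]
which is odd in $s$. This proves \eqref{eq:det}. Finally, $P_{-\lambda}=P_\lambda$ because $\eta_{-\lambda}=\eta_\lambda$.
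\end{proof}

\subsection{The proof of Theorem \ref{thm:B}}\label{sec:proof}
Absolute convergence follows from Proposition \ref{prop:growth}. Since $\eta_\lambda=\eta_{-\lambda}$, we may replace $a$ by $|a|$ in \eqref{eq:char}. With \eqref{eq:det}, this gives
\begin{equation}\label{eq:prod}
R_F(\sigma)=\prod_\lambda\cZ_\lambda(\sigma-\lambda)^{-1}=\prod_\lambda\mathcal D_\lambda(\sigma^2-2\lambda\sigma)^{-1}e^{-P_\lambda(\sigma-\lambda)}.
\end{equation}
So $R_F$ is meromorphic. At $\sigma=0$ the exponential factors cancel, because $P_\lambda$ is odd and $P_{-\lambda}=P_\lambda$.

By \eqref{eq:kuga} and \eqref{eq:sum},
\begin{equation}\label{eq:heat}
\Trs\big[Ne^{-t\Box^Z}\big]=-\sum_\lambda e^{-t\lambda^2}\Trs\big[e^{-tA^Z_\lambda}\big].
\end{equation}
In particular, \eqref{eq:expansion} holds and $T(F)$ is well defined. Let $r_\lambda$ be the order of $\mathcal D_\lambda$ at $0$, and write $\mathcal D_\lambda(z)=d_\lambda z^{r_\lambda}(1+\cO(z))$. By \eqref{eq:T} and \eqref{eq:heat}, we have $\prod_\lambda d_\lambda^{-1}=T(F)^2$. Pairing $\lambda$ with $-\lambda$ in \eqref{eq:prod}, we obtain \eqref{eq:lead} with
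\begin{equation}\label{eq:Cr}
C_F=\prod_{\lambda>0}(-4\lambda^2)^{-r_\lambda},\qquad r_F=-2\sum_{\lambda\ge0}r_\lambda .
\end{equation}

It remains to show that all the $r_\lambda$ vanish when $F$ is acyclic. For compact quotients this is proved in \cite[Section 8]{Sh18} and \cite{Sh21}. We include a short argument based on \eqref{eq:orb}.

Suppose that $r_\lambda\ne0$. Then $L^2(\Gamma\backslash G,\rho)$ contains an irreducible unitary representation $\pi$ with $C^\pi=C^V$ and $\dim(\pi\otimes\widehat\eta_\lambda)^K\ne0$. By \eqref{eq:trpi}, we can choose $\phi$ with $\Tr[\pi(f_\phi)]\ne0$. Let $\Theta_\pi$ be the character of $\pi$. The Weyl integration formula and Proposition \ref{prop:semi} show that $\Tr[\pi(f_\phi)]$ is a constant multiple of
\[
\int_H(\Delta_G\Theta_\pi)(e^ak)\,\widehat\phi(a)\,\Delta_M(k)\Tr[\eta_\lambda(k)]\,da\,dk .
\]
The group $H$ is connected and has no real roots. By Harish-Chandra's theorem \cite[Chapter X]{Kn}, $\Delta_G\Theta_\pi$ is thus an exponential polynomial on $H$, whose exponents represent the infinitesimal character of $\pi$.

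As the integral is not zero, one of these exponents has the form $(\nu,-\xi)$, where $\xi$ is a weight of $\Delta_M\Tr[\eta_\lambda]$. The equality $C^\pi=C^V$ gives $\nu=\pm\lambda$. By \eqref{eq:weights}, $\pi$ has the infinitesimal character of the dual of a constituent of $V\otimes\bC$.

By the theorems of Salamanca-Riba \cite{SR} and of Vogan and Zuckerman \cite{VZ}, an irreducible unitary representation with this property satisfies $H^\cdot(\fg,K;\pi\otimes V)\ne0$. So $\ker\Box^Z\ne0$, and $H^\cdot(Z,F)\ne0$ by \eqref{eq:hodge}. The proof of Theorem \ref{thm:B} is complete. \qed

\section{Arithmetic consequences}\label{Sec:arith}
We end by deriving the two corollaries. Subsection \ref{sec:int} treats integral local systems, and subsection \ref{sec:SL3} the group $\SL_3(\bZ)$.

\subsection{Integral local systems}\label{sec:int}
Corollary \ref{cor:C} follows from Theorems \ref{thm:A} and \ref{thm:B} together with (R3). We now check that its hypotheses can always be met.

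\begin{re}\label{re:exist}
There are finitely many $\Gamma$-conjugacy classes of parabolic subgroups. For a large prime $p$, strong approximation shows that $\Gamma$ maps onto $\bG(\bF_p)$. It also shows that each $\Gamma\cap\bU(\bQ)$ maps onto the unipotent radical of a proper parabolic subgroup of $\bG(\bF_p)$. The group $\bG(\bF_p)$ has cuspidal representations \cite{DL}, and these pull back to cuspidal representations of $\Gamma$. By adding Galois conjugates and taking a multiple, we obtain a cuspidal $\rho$ defined over $\bQ$.

If $\delta(G)=1$, there is a representation $V_0$ of $\bG$ over $\bQ$ none of whose complex constituents is isomorphic to its twist by $\theta$ \cite[Section 8.1]{BV}. Take $V=V_0\oplus V_0^*$. Then $H^\cdot(\fg,K;\pi\otimes V)=0$ for every unitary $\pi$, by \cite[II.6.12]{BW}. So $F$ is acyclic by Proposition \ref{prop:cusp}, and $V\otimes\rho$ contains a $\Gamma$-stable lattice.
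\end{re}

\subsection{The proof of Corollary \ref{cor:D}}\label{sec:SL3}
By the work of Bass, Milnor and Serre \cite{BMS}, $\Gamma$ is a congruence subgroup, and every finite dimensional unitary representation of $\Gamma$ is trivial on a congruence subgroup. We show that an acyclic $\rho$ is cuspidal.

The dual of $\rho$ is its complex conjugate, so it is also acyclic. By Poincar\'e-Lefschetz duality, the Borel-Serre boundary is acyclic for $\rho$. Write $\Gamma_\bP=\Gamma\cap\bP(\bQ)$. The Mayer-Vietoris sequence of the boundary gives, in every degree,
\begin{equation}\label{eq:MV}
\bigoplus_\bP H^i(\Gamma_\bP,\rho)\simeq\bigoplus_{\mathbf B}H^i(\Gamma_{\mathbf B},\rho).
\end{equation}
Here $\bP$ and $\mathbf B$ run over the $\Gamma$-conjugacy classes of maximal and minimal parabolic subgroups.

As $\Gamma$ is neat, $\Gamma_{\mathbf B}$ is a lattice in the Heisenberg group. So $H^3(\Gamma_{\mathbf B},\rho)$ and $H^0(\Gamma_{\mathbf B},\rho)$ have the same dimension. The group $\Gamma_\bP$ is an extension by $\Gamma_\bU\simeq\bZ^2$ of a free subgroup $\Gamma_\bP'$ of finite index in $\SL_2(\bZ)$. Hence $H^3(\Gamma_\bP,\rho)=H^1(\Gamma_\bP',\rho^{\Gamma_\bU})$, and
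\[
\dim H^3(\Gamma_\bP,\rho)-\dim H^0(\Gamma_\bP,\rho)=-\chi(\Gamma'_\bP)\dim\rho^{\Gamma_\bU}\ge0 .
\]
By \eqref{eq:MV}, the sum of these numbers over $\bP$ is zero. Since $\chi(\Gamma_\bP')<0$, we get $\rho^{\Gamma_\bU}=0$ for every maximal $\bP$. Thus $\rho$ is cuspidal, and Corollary \ref{cor:C} applies.

It remains to identify $R_F$. An element of $H$ has either a nonreal eigenvalue or a repeated one. A repeated eigenvalue of an element of $\SL_3(\bZ)$ is rational, hence equal to $\pm1$. So the classes in $[\Gamma_+]$ with $e_\gamma\ne0$ are those with a nonreal eigenvalue.

By neatness, such an element $\gamma$ generates a complex cubic field. By Dirichlet's unit theorem, its centralizer in $\Gamma$ is infinite cyclic. If $\gamma$ is the $j$-th power of a generator, with $j\ge1$, then $e_\gamma=1$ and $v_\gamma=l_\gamma/j$. So $\chi_{[\gamma]}=1/j$, and \eqref{eq:R} becomes \eqref{eq:euler}. \qed

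\begin{thebibliography}{BGV04}

\bibitem[ARS21]{ARS} P.~Albin, F.~Rochon, and D.~Sher, \emph{Resolvent, heat kernel, and torsion under degeneration to fibered cusps}, Mem. Amer. Math. Soc. \textbf{269} (2021).

\bibitem[A86]{A86} J.~Arthur, \emph{On a family of distributions obtained from orbits}, Canad. J. Math. \textbf{38} (1986), 179--214.

\bibitem[A89]{A89} J.~Arthur, \emph{The $L^2$-Lefschetz numbers of Hecke operators}, Invent. Math. \textbf{97} (1989), 257--290.

\bibitem[A05]{A05} J.~Arthur, \emph{An introduction to the trace formula}, Clay Math. Proc., vol.~4, Amer. Math. Soc., 2005, pp.~1--263.

\bibitem[BMS67]{BMS} H.~Bass, J.~Milnor, and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem[BV13]{BV} N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013), 391--447.

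\bibitem[Be25]{Be} T.~Berland, \emph{Asymptotics of analytic torsion for congruence quotients of $\SL(n,\bR)/\mathrm{SO}(n)$}, arXiv:2507.10339.

\bibitem[BGV04]{BGV} N.~Berline, E.~Getzler, and M.~Vergne, \emph{Heat kernels and Dirac operators}, Springer, 2004.

\bibitem[B11]{B11} J.-M.~Bismut, \emph{Hypoelliptic Laplacian and orbital integrals}, Ann. of Math. Studies, vol.~177, Princeton Univ. Press, 2011.

\bibitem[BZ92]{BZ} J.-M.~Bismut and W.~Zhang, \emph{An extension of a theorem by Cheeger and M\"uller}, Ast\'erisque \textbf{205} (1992).

\bibitem[Bo69]{Bo69} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[Bo81]{Bo81} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, Manifolds and Lie groups, Progr. Math., vol.~14, Birkh\"auser, 1981, pp.~21--55.

\bibitem[BS73]{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.

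\bibitem[BW00]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second ed., Amer. Math. Soc., 2000.

\bibitem[Bou94]{Bou} A.~Bouaziz, \emph{Int\'egrales orbitales sur les alg\`ebres de Lie r\'eductives}, Invent. Math. \textbf{115} (1994), 163--207.

\bibitem[C79]{Ch} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. (2) \textbf{109} (1979), 259--322.

\bibitem[CGT82]{CGT} J.~Cheeger, M.~Gromov, and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem[DH05]{DH} A.~Deitmar and W.~Hoffmann, \emph{Asymptotics of class numbers}, Invent. Math. \textbf{160} (2005), 647--675.

\bibitem[DL76]{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. (2) \textbf{103} (1976), 103--161.

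\bibitem[D82]{Do} H.~Donnelly, \emph{On the cuspidal spectrum for finite volume symmetric spaces}, J. Differential Geom. \textbf{17} (1982), 239--253.

\bibitem[FL11]{FL} T.~Finis and E.~Lapid, \emph{On the continuity of Arthur's trace formula: the semisimple terms}, Compos. Math. \textbf{147} (2011), 784--802.

\bibitem[F86]{F86} D.~Fried, \emph{Analytic torsion and closed geodesics on hyperbolic manifolds}, Invent. Math. \textbf{84} (1986), 523--540.

\bibitem[F87]{F87} D.~Fried, \emph{Lefschetz formulas for flows}, Contemp. Math., vol.~58, Part III, Amer. Math. Soc., 1987, pp.~19--69.

\bibitem[H71]{Ha} G.~Harder, \emph{A Gauss-Bonnet formula for discrete arithmetically defined groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{4} (1971), 409--455.

\bibitem[Has98]{Has} A.~Hassell, \emph{Analytic surgery and analytic torsion}, Comm. Anal. Geom. \textbf{6} (1998), 255--289.

\bibitem[K86]{Kn} A.~W.~Knapp, \emph{Representation theory of semisimple groups}, Princeton Univ. Press, 1986.

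\bibitem[MM17]{MM} J.~Matz and W.~M\"uller, \emph{Analytic torsion of arithmetic quotients of the symmetric space $\SL(n,\bR)/\mathrm{SO}(n)$}, Geom. Funct. Anal. \textbf{27} (2017), 1378--1449.

\bibitem[Mi62]{Mi62} J.~Milnor, \emph{A duality theorem for Reidemeister torsion}, Ann. of Math. (2) \textbf{76} (1962), 137--147.

\bibitem[Mi66]{Mi66} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. \textbf{72} (1966), 358--426.

\bibitem[MS91]{MS} H.~Moscovici and R.~J.~Stanton, \emph{$R$-torsion and zeta functions for locally symmetric manifolds}, Invent. Math. \textbf{105} (1991), 185--216.

\bibitem[M78]{Mu78} W.~M\"uller, \emph{Analytic torsion and $R$-torsion of Riemannian manifolds}, Adv. Math. \textbf{28} (1978), 233--305.

\bibitem[M93]{Mu93} W.~M\"uller, \emph{Analytic torsion and $R$-torsion for unimodular representations}, J. Amer. Math. Soc. \textbf{6} (1993), 721--753.

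\bibitem[MR20]{MR20} W.~M\"uller and F.~Rochon, \emph{Analytic torsion and Reidemeister torsion on hyperbolic manifolds with cusps}, Geom. Funct. Anal. \textbf{30} (2020), 910--954.

\bibitem[MR24]{MR24} W.~M\"uller and F.~Rochon, \emph{On the growth of torsion in the cohomology of some arithmetic groups of $\bQ$-rank one}, arXiv:2401.14205.

\bibitem[Pa09]{Pa} J.~Park, \emph{Analytic torsion and Ruelle zeta functions for hyperbolic manifolds with cusps}, J. Funct. Anal. \textbf{257} (2009), 1713--1758.

\bibitem[Pf13]{Pf} J.~Pfaff, \emph{A gluing formula for the analytic torsion on hyperbolic manifolds with cusps}, arXiv:1312.6384.

\bibitem[R68]{Ra} M.~S.~Raghunathan, \emph{A note on quotients of real algebraic groups by arithmetic subgroups}, Invent. Math. \textbf{4} (1968), 318--335.

\bibitem[RR72]{RR} R.~Ranga Rao, \emph{Orbital integrals in reductive groups}, Ann. of Math. (2) \textbf{96} (1972), 505--510.

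\bibitem[RS71]{RS} D.~B.~Ray and I.~M.~Singer, \emph{$R$-torsion and the Laplacian on Riemannian manifolds}, Adv. Math. \textbf{7} (1971), 145--210.

\bibitem[SR99]{SR} S.~A.~Salamanca-Riba, \emph{On the unitary dual of real reductive Lie groups and the $A_{\mathfrak g}(\lambda)$ modules: the strongly regular case}, Duke Math. J. \textbf{96} (1999), 521--546.

\bibitem[S18]{Sh18} S.~Shen, \emph{Analytic torsion, dynamical zeta functions, and the Fried conjecture}, Anal. PDE \textbf{11} (2018), 1--74.

\bibitem[S21]{Sh21} S.~Shen, \emph{Analytic torsion, dynamical zeta function, and the Fried conjecture for admissible twists}, Comm. Math. Phys. \textbf{387} (2021), 1215--1255.

\bibitem[SY17]{SY} S.~Shen and J.~Yu, \emph{Flat vector bundles and analytic torsion on orbifolds}, arXiv:1704.08369.

\bibitem[VZ84]{VZ} D.~A.~Vogan and G.~J.~Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compositio Math. \textbf{53} (1984), 51--90.

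\bibitem[V87]{Vo} A.~Voros, \emph{Spectral functions, special functions and the Selberg zeta function}, Comm. Math. Phys. \textbf{110} (1987), 439--465.

\end{thebibliography}
\end{document}
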